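\documentclass[12pt,letterpaper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Maj}{\mathrm{Maj}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ph}{\varphi}

\title{On the Isoperimetric Optimality of Majority Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a Boolean function $f$, define the sensitivity $s_f(x)$ to be the number of neighbors of $x$ at which $f$ differs from $f(x)$. Let $\ph(0)=0$ and $\ph(k)=4^k/\binom{2k}{k}$ for $k\ge 1$, and let $I$ be the Gaussian isoperimetric function. We prove that $\E\ph(s_f)\ge 2\sqrt{2\pi}\,I(\E f)$, with equality exactly for constants and for majorities of any odd number of variables. This determines the infimum of $\E g(s_f)$ over balanced functions for every nonnegative $g$ with $g(0)=0$. In particular, it gives an exact form of Margulis' trade-off between the edge boundary and the two-sided vertex boundary, and it shows that majority minimizes $\E s_f^\beta$ for $0<\beta<1/2$ in all large dimensions. The result sharpens Bobkov's inequality for sets, and it contains the bound $\E\sqrt{s_f}\ge 1$ of Durcik, Ivanisvili, Roos, and Xie for balanced $f$.
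\end{abstract}

\section{Introduction}

We call a map $f:\{0,1\}^n\to\{0,1\}$ a \textit{Boolean function}, and we call it \textit{balanced} if $\E f=1/2$ under the uniform measure. The \textit{sensitivity} $s_f(x)$ is the number of coordinates $i$ such that changing $x_i$ changes $f(x)$. Thus $\E s_f$ measures the edge boundary between $f^{-1}(0)$ and $f^{-1}(1)$, while $\Pr[s_f>0]$ measures the vertex boundary, counted on both sides. For odd $\ell$, an \textit{$\ell$-majority} is a function obtained from the indicator of $x_1+\cdots+x_\ell>\ell/2$ by permuting and negating coordinates. We write $\Maj_\ell$ for any such function, and $1$-majorities are called \textit{dictators}. The two classical isoperimetric theorems for the cube are due to Harper.

\begin{thm}[\cite{Harper64,Harper66}]\label{thm:Harper}
If $f$ is a balanced Boolean function of $n$ variables, then $\E s_f\ge \E s_{\Maj_1}=1$. If $n$ is odd, then also $\Pr[s_f>0]\ge\Pr[s_{\Maj_n}>0]$.
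\end{thm}

Each of the two extremal functions does badly in the other problem. Margulis~\cite{Margulis} showed that this is unavoidable: the product of the two boundaries of a balanced function is at least an absolute constant. Talagrand~\cite{Talagrand} strengthened this to a lower bound on $\E\sqrt{s_f}$, and Bobkov~\cite{Bobkov} found a version from which the Gaussian isoperimetric inequality follows. We refer to the book of O'Donnell~\cite{ODonnell} for background.

\begin{defn}
Let $\Phi$ be the standard normal distribution function. The \textit{Gaussian isoperimetric function} is $I(t)=\Phi'(\Phi^{-1}(t))$ for $0<t<1$, with $I(0)=I(1)=0$.
\end{defn}

For Boolean functions, Bobkov's inequality reads $\E\sqrt{s_f}\ge 2I(\E f)$. Sharp bounds on the moments $\E s_f^\beta$ were obtained for smaller and smaller $\beta$ by Kahn and Park~\cite{KP}, by Beltran, Ivanisvili, and Madrid~\cite{BIM}, and by Durcik, Ivanisvili, and Roos~\cite{DIR}. Durcik, Ivanisvili, Roos, and Xie then reached the exponent $1/2$, below which there is no dimension-free bound.

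\begin{thm}[\cite{DIRX}]\label{thm:old}
If $f$ is a balanced Boolean function, then $\E\sqrt{s_f}\ge 1$.
\end{thm}

Theorem~\ref{thm:old} describes the dictator end of Margulis' trade-off. It leaves open how small the vertex boundary can be when the edge boundary is larger. It also leaves open the range $\beta<1/2$ of the problem, raised in~\cite{BIM}, of finding the least $\beta$th moment of the boundary in a given dimension.

The second problem is the low-noise limit of a question about noise stability. Let $p_f(x)$ be the probability that $f$ equals $1$ at a copy of $x$ whose bits are flipped independently with probability $\varepsilon$, and let
\[S_{q,\varepsilon}(f)=\E\left[p_f^q+(1-p_f)^q\right].\]
One seeks to maximize this quantity for $q>1$ and to minimize it for $q<1$. Following a conjecture of Mossel and O'Donnell~\cite{MO}, Yu and Tan~\cite[Chapter 11]{YT} asked whether the optimum over balanced functions is attained by a majority. Dictators were recently shown to be optimal for $1/2\le q\le 9$ by Javanmard, Mirrokni, and Woodruff~\cite{JMW}, and for $1/2\le q<1$ also by Chen, Watanabe, and Yu~\cite{CWY}. For $q<1/2$ dictators are not optimal in general.

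Our main result needs one more definition.

\begin{defn}
Let $\ph(0)=0$, and let $\ph(k)=4^k/\binom{2k}{k}$ for $k\ge 1$.
\end{defn}

For example, $\ph(1)=2$, $\ph(2)=8/3$, and $\ph(3)=16/5$. The only nonzero sensitivity of a $(2k-1)$-majority is $k$, and
\begin{equation}\label{eq:maj}
\Pr[s_{\Maj_{2k-1}}=k]=2/\ph(k).
\end{equation}
Hence $\E\ph(s_f)=2$ for every majority $f$, whatever its size.

The proof of Theorem~\ref{thm:old} uses induction on the dimension and a computer-assisted two-point inequality. Using a symmetrization argument instead, we prove an inequality which is tight for all majorities at once.

\begin{thm}\label{thm:main}
Every Boolean function $f$ satisfies
\[\E\ph(s_f)\ge 2\sqrt{2\pi}\,I(\E f),\]
with equality if and only if $f$ is constant or an $\ell$-majority for some odd $\ell$. In particular, $\E\ph(s_f)\ge 2$ if $f$ is balanced.
\end{thm}

It follows that for balanced functions, every dimension-free lower bound on a function of the sensitivity can be checked on majorities alone.

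\begin{cor}\label{cor:g}
If $g:\{0,1,2,\ldots\}\to[0,\infty)$ satisfies $g(0)=0$, then every balanced Boolean function $f$ has
\[\E g(s_f)\ge\inf_{\ell\text{ odd}}\E g(s_{\Maj_\ell}).\]
\end{cor}

For the trade-off between the two boundaries, we find that the optimal convex curve is the polygon through the majorities.

\begin{cor}\label{cor:Margulis}
For every $k\ge 1$, every balanced Boolean function $f$ satisfies
\[\E s_f+(k+1)\Pr[s_f>0]\ge\frac{2(2k+1)}{\ph(k)},\]
with equality if and only if $f$ is a $(2k-1)$-majority or a $(2k+1)$-majority. In particular, if $\ell$ is odd and $\E s_f\le\E s_{\Maj_\ell}$, then $\Pr[s_f>0]\ge\Pr[s_{\Maj_\ell}>0]$.
\end{cor}

The last statement is a form of Harper's vertex-isoperimetric theorem in which the edge boundary takes the place of the dimension. We also solve the moment problem below the exponent $1/2$ in large dimensions, and with it the low-noise case of the question of Yu and Tan in this range.

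\begin{cor}\label{cor:moments}
Let $0<\beta<1/2$, let $n$ be sufficiently large in terms of $\beta$, and let $\ell$ be the largest odd number with $\ell\le n$. The balanced functions of $n$ variables which minimize $\E s_f^\beta$ are exactly the $\ell$-majorities. The same holds for $S_{\beta,\varepsilon}(f)$ if $\varepsilon>0$ is sufficiently small in terms of $n$ and $\beta$.
\end{cor}

Neither side of Theorem~\ref{thm:main} can be improved. By \eqref{eq:maj}, no positive value of $\ph$ can be lowered, and the proof of Lemma~\ref{lem:limit} shows that Hamming balls are asymptotically tight at every density. Since $\ph(k)\le 2\sqrt k$, the theorem gives
\[\E\sqrt{s_f}\ge\sqrt{2\pi}\,I(\E f).\]
This replaces the constant $2$ in Bobkov's inequality for sets by the best possible one, as dictators show. It contains Theorem~\ref{thm:old}, and by Lemma~\ref{lem:I}(ii) it also contains the sharp Poincar\'e inequality $\E\sqrt{s_f}\ge 4\,\E f\,(1-\E f)$ of~\cite{DIRX}.

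We stress that all of our results count boundary vertices on both sides. The papers \cite{Margulis,Talagrand,KP,BIM,DIR,DIRX} also prove bounds for a single side, which Theorem~\ref{thm:main} does not imply. We return to this at the end of the paper.

\section{Proof of Theorem~\ref{thm:main}}

Throughout we write $Q_n=\{0,1\}^n$ and
\[J=2\sqrt{2\pi}\,I,\qquad \Per(f)=\E\ph(s_f),\qquad D(f)=\Per(f)-J(\E f),\]
so our goal is to show $D(f)\ge 0$. We will make $f$ symmetric in more and more coordinates without increasing $D(f)$, and then apply the central limit theorem. The idea of symmetrizing one coordinate at a time, with a further coordinate used to break ties, comes from the pushing-pulling method of Ahlswede and Khachatrian~\cite{AK}; see also Filmus~\cite{Filmus} for a weighted version. Here the ties are broken at random in a way that preserves $\E f$ on average.

Recall that $I(t)=I(1-t)$, that $I(1/2)=1/\sqrt{2\pi}$, and that $I''=-1/I$, so $I$ is concave. Let $c_k=\ph(k)-\ph(k-1)$. For $k\ge1$ we have $\ph(k+1)/\ph(k)=(2k+2)/(2k+1)$, and hence
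\begin{equation}\label{eq:c}
c_{k+1}=\frac{\ph(k)}{2k+1}=\frac{\ph(k+1)}{2k+2}=\ph(k)-\frac{k}{k+1}\ph(k+1).
\end{equation}
It follows that $c_1>c_2>\cdots>0$, so $\ph$ is strictly increasing and strictly concave. The sequence $\ph(k)^2/(k+1/4)$ is strictly decreasing for $k\ge 1$ because $(2k+2)^2(4k+1)<(2k+1)^2(4k+5)$, and it tends to $\pi$ by Stirling's formula. Thus
\begin{equation}\label{eq:wallis}
\ph(k)^2>\pi(k+1/4)\qquad\text{and}\qquad c_{k+1}^2>\frac{\pi}{4k+4}\qquad\text{for all }k\ge 1.
\end{equation}
Similarly $\ph(k)^2/k$ is decreasing, which gives the bound $\ph(k)\le 2\sqrt k$ used above.

We start with the standard shifting operations; see for example \cite{Frankl}.

\begin{defn}
Let $\sigma:Q_n\to Q_n$ either negate a coordinate $i$, in which case we set $H=\{x:x_i=1\}$, or swap two coordinates $i<j$, in which case we set $H=\{x:x_i=1,\ x_j=0\}$. The \textit{compression} $f^\sigma$ is equal to $\max\{f,f\circ\sigma\}$ on $H$, to $\min\{f,f\circ\sigma\}$ on $\sigma H$, and to $f$ at the fixed points of $\sigma$. We call $f$ \textit{shifted} if $f^\sigma=f$ for every such $\sigma$.
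\end{defn}

In other words, $f$ is shifted if its value never drops when a $0$ is changed to a $1$ or a $1$ is moved to the left. Compressions preserve $\E f$. Any compression which changes $f$ increases $\sum_x f(x)\sum_i(n+1-i)x_i$, so every Boolean function becomes shifted after finitely many compressions.

\begin{lem}\label{lem:compress}
If $g$ is strictly increasing and strictly concave on $\{0,1,2,\ldots\}$, then $\E g(s_{f^\sigma})\le\E g(s_f)$. If equality holds and $f^\sigma$ is an $\ell$-majority, then so is $f$.
\end{lem}
\begin{proof}
If $\sigma x=x$, then $\sigma$ permutes the neighbors of $x$, so the sensitivity at $x$ does not change. It remains to compare the contributions of each pair $x,\sigma x$ with $x\in H$. Every neighbor $y$ of $x$ lies in $H$, is fixed by $\sigma$, or equals $\sigma x$, and the neighbors of $\sigma x$ are the points $\sigma y$.

First suppose $f(x)=f(\sigma x)=a$. Let $A$ be the set of neighbors $y$ of $x$ with $f(y)\ne a$, and let $A'$ be the set of those with $f(\sigma y)\ne a$. The compression replaces the sensitivities $|A|,|A'|$ by $|A\cup A'|,|A\cap A'|$ in some order. By concavity this does not increase the contribution of the pair, and it strictly decreases it unless $A$ and $A'$ are nested.

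Now suppose $f(x)\ne f(\sigma x)$, and let $x'\in\{x,\sigma x\}$ have $f(x')=1$. We have $f^\sigma(x)=1$, and a neighbor $y\ne\sigma x$ of $x$ has $f^\sigma(y)=0$ only if $f(y)=f(\sigma y)=0$. Hence $s_{f^\sigma}(x)\le s_f(x')$, and in the same way $s_{f^\sigma}(\sigma x)\le s_f(\sigma x')$. This proves the inequality.

Assume that equality holds, and let $U$ and $W$ be the sets of $x\in H$ with $f(x)>f(\sigma x)$ and $f(x)<f(\sigma x)$, respectively. If $x\in U$ had a neighbor in $W$, then we would have $s_{f^\sigma}(x)<s_f(x)$. If a point of $H\setminus(U\cup W)$ had neighbors in both $U$ and $W$, then its sets $A,A'$ would not be nested. Thus $U$ and $W$ are at distance at least $3$ in the subcube $H$.

On the other hand, $U\cup W=\{x\in H:f^\sigma(x)>f^\sigma(\sigma x)\}$. If $f^\sigma$ is a majority, then this set has the form $\{x\in H:\alpha\le h(x)\le\alpha'\}$, where $h(x)$ counts the true literals of the majority among the coordinates not affected by $\sigma$. Any two points of such a set are joined inside it by steps of length at most $2$. Therefore $W$ or $U$ is empty, which means $f=f^\sigma$ or $f=f^\sigma\circ\sigma$.
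\end{proof}

The benefit of shifting is that it makes $\Per$ linear. For $x\in Q_n$ let $\rk_i(x)=|\{l\le i:x_l=x_i\}|$, and let $x^{i\to a}$ be $x$ with its $i$th coordinate set to $a$. For any $F:Q_n\to\mathbb{R}$ define
\[\Lambda(F)=\E\sum_{i=1}^n c_{\rk_i(x)}\left(F(x^{i\to1})-F(x^{i\to 0})\right).\]

\begin{lem}\label{lem:linear}
If $f$ is a shifted Boolean function, then $\Per(f)=\Lambda(f)$.
\end{lem}
\begin{proof}
Since $f$ is monotone, $f(x^{i\to1})-f(x^{i\to0})$ is $1$ if changing $x_i$ changes $f(x)$, and is $0$ otherwise. If $f(x)=0$, then these sensitive coordinates are zeros of $x$, and because $f$ is shifted they are the first $s_f(x)$ zeros. If $f(x)=1$, they are likewise the first $s_f(x)$ ones. In both cases the sum over $i$ equals $c_1+\cdots+c_{s_f(x)}=\ph(s_f(x))$.
\end{proof}

We next describe the functions which arise during the symmetrization.

\begin{defn}
For $u\in Q_L$ let $z(u)$ be the number of zeros of $u$. For $0\le j\le L+1$, the \textit{ball} $b_{L,j}$ is the indicator of $z(u)<j$. We write $w_{L,j}=\binom Lj2^{-L}$ and $M_{L,j}=\E b_{L,j}$. We let $\cF(L,r)$ be the set of shifted Boolean functions $f(u,y)$ on $Q_L\times Q_r=Q_{L+r}$ which are symmetric in the coordinates of $u$.
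\end{defn}

Only the layers $z(u)=j$ and $z(u)=j-1$ have nonzero sensitivity for $b_{L,j}$, so for $1\le j\le L$ we have
\begin{equation}\label{eq:ball}
\Per(b_{L,j})=\ph(j)w_{L,j}+\ph(L-j+1)w_{L,j-1}.
\end{equation}

\begin{lem}\label{lem:height}
The members of $\cF(L,r)$ are exactly the functions $f(u,y)=b_{L,\theta(y)}(u)$ for which $\theta:Q_r\to\{0,\ldots,L+1\}$ has the following properties:
\begin{itemize}
\item[(a)] The value $\theta(y)$ never drops when a $1$ of $y$ is moved to the left, and
\item[(b)] We have $0\le\theta(y^{i\to1})-\theta(y^{i\to0})\le 1$ for all $y$ and $i$.
\end{itemize}
Moreover, if $\theta$ satisfies only (b), then $f$ can be turned into a member of $\cF(L,r)$ by compressions.
\end{lem}
\begin{proof}
A monotone symmetric function is a ball, so every member of $\cF(L,r)$ has the stated form for some $\theta$. A function of this form is invariant under compressions involving only $u$. Invariance under those involving only $y$ is equivalent to (a) and the lower bound in (b). Invariance under swapping $y_i$ with a coordinate of $u$ says that $1\le z(u)<\theta(y^{i\to1})$ implies $z(u)-1<\theta(y^{i\to0})$, which is equivalent to the upper bound in (b).

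For the last statement, let $\sigma$ swap two coordinates of $y$. The compression replaces $\theta$ by $\max\{\theta,\theta\circ\sigma\}$ off $\sigma H$ and by $\min\{\theta,\theta\circ\sigma\}$ off $H$. Both of these functions satisfy (b), and no edge joins $H$ to $\sigma H$, so (b) is preserved. After finitely many such compressions (a) holds as well.
\end{proof}

The theorem holds asymptotically for functions which are symmetric in all but a bounded number of coordinates.

\begin{lem}\label{lem:limit}
For fixed $r$, we have $\liminf_{L\to\infty}\min_{f\in\cF(L,r)}D(f)\ge 0$.
\end{lem}
\begin{proof}
Let $f\in\cF(L,r)$ and let $\theta$ be as in Lemma~\ref{lem:height}. Ignoring the sensitive coordinates of $y$ gives $\Per(f)\ge\E_y\Per(b_{L,\theta(y)})$. Any two values of $\theta$ differ by at most $r$, so $|\E f-M_{L,\theta(y)}|\le r\max_j w_{L,j}=o(1)$ for all $y$. As $J$ is uniformly continuous, it suffices to prove $\liminf D(b_{L,j})\ge0$ for every sequence $j=j(L)$.

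Passing to a subsequence, we may assume $(2j-L)/\sqrt L\to\zeta\in[-\infty,\infty]$, so that $M_{L,j}\to\Phi(\zeta)$. If $\zeta$ is infinite, then $J(M_{L,j})\to 0$ and we are done. Otherwise $\sqrt L\,w_{L,j}$ and $\sqrt L\,w_{L,j-1}$ both tend to $2\Phi'(\zeta)$ by the de Moivre--Laplace theorem, while $\ph(j)$ and $\ph(L-j+1)$ are both asymptotic to $\sqrt{\pi L/2}$. By \eqref{eq:ball}, $\Per(b_{L,j})\to2\sqrt{2\pi}\,\Phi'(\zeta)=J(\Phi(\zeta))$.
\end{proof}

Our symmetrization will change $\E f$ slightly, and we need two lower bounds on $I$ to control the effect of this on $J(\E f)$. The first is proved by a one-dimensional comparison in the spirit of Caffarelli~\cite{Caffarelli}.

\begin{lem}\label{lem:I}
The following hold.
\begin{itemize}
\item[(i)] For $1\le j\le L$ we have $I(M_{L,j})\ge jw_{L,j}/\sqrt{L+1}$.
\item[(ii)] For $0\le t\le 1$ we have $I(t)\ge 4t(1-t)/\sqrt{2\pi}$.
\end{itemize}
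\end{lem}
\begin{proof}
For (i), let $G(t)$ be the probability that $z(u)<j$ when the bits of $u\in Q_L$ are independently equal to $1$ with probability $p=e^t/(1+e^t)$. Then $G$ increases from $0$ to $1$ on the real line, and
\[G'(t)=j\binom Ljp^{L-j+1}(1-p)^j,\qquad(\log G')''=-(L+1)p(1-p)\ge-C,\]
where $C=(L+1)/4$. The function $R=G'\circ G^{-1}$ on $(0,1)$ tends to $0$ at both endpoints and satisfies $R''\ge-C/R$. If $R-\sqrt C\,I$ had a positive maximum, then at the maximum point we would have
\[0\ge R''-\sqrt C\,I''\ge-\frac CR+\frac{\sqrt C}{I}>0,\]
which is absurd. Thus $R\le\sqrt C\,I$. Evaluating at $G(0)=M_{L,j}$, where $R$ equals $jw_{L,j}/2$, gives (i).

For (ii), by symmetry it suffices to show that $h(t)=I(t)-4t(1-t)/\sqrt{2\pi}$ is nonnegative on $[0,1/2]$. The function $h''=8/\sqrt{2\pi}-1/I$ is increasing on $(0,1/2]$, negative near $0$, and positive at $1/2$. So for some $t_0$, the function $h$ is concave on $[0,t_0]$ and convex on $[t_0,1/2]$. Since $h(1/2)=h'(1/2)=0$ we have $h\ge0$ on $[t_0,1/2]$, and since $h(0)=0$ we then have $h\ge 0$ on $[0,t_0]$.
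\end{proof}

The key definition for the rest of the proof is the following random rounding of $j/L$.

\begin{defn}\label{def:tau}
Let $1\le j\le L-1$, and write $\rho=j/L$, $w=w_{L,j}$, and $M=M_{L,j}$. Let $\tau_j$ be the random variable with mean $\rho$ which takes values in $\{0,1/2\}$ if $\rho\le 1/2$ and in $\{1/2,1\}$ if $\rho\ge1/2$. Thus $\Pr[\tau_j=1/2]=2\min\{\rho,1-\rho\}$. We define the \textit{gain} $\delta_j$ and the \textit{loss} $\lambda_j$ by
\[\delta_j=w\,|1-2\rho|\,c_{\min\{j,L-j\}+1},\qquad\lambda_j=J(M+\rho w)-\E J(M+\tau_jw).\]
\end{defn}

If $j=L/2$, then $\tau_j$ is constant and $\delta_j=\lambda_j=0$. In every other case the gain exceeds the loss.

\begin{lem}\label{lem:twoPoint}
If $1\le j\le L-1$ and $j\ne L/2$, then $\lambda_j<\delta_j$.
\end{lem}
\begin{proof}
Both quantities are unchanged when $j$ is replaced by $L-j$, since $J(t)=J(1-t)$. We may therefore assume $j<L/2$. With $K(t)=\min\{(1-2\rho)t,\,2\rho(1-t)\}$, integration by parts gives
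\[\lambda_j=J(M+\rho w)-(1-2\rho)J(M)-2\rho J(M+w/2)=\frac{w^2}{4}\int_0^1\frac{2\sqrt{2\pi}\,K(t)}{I(M+tw/2)}\,dt.\]
We have $\int_0^1K(t)\,dt=\rho(1-2\rho)$ and $\int_0^1tK(t)\,dt=\nu\rho(1-2\rho)$, where $\nu=(1+2\rho)/3$. Since $1/I$ is convex, it follows that
\[\lambda_j\le\sqrt{\pi/2}\;w^2\rho(1-2\rho)A,\qquad\text{where}\quad A=\frac{1-\nu}{I(M)}+\frac{\nu}{I(M+w/2)}.\]
It thus suffices to prove
\begin{equation}\label{eq:goal}
\sqrt{\pi/2}\;\rho wA<c_{j+1}.
\end{equation}

First suppose $L\ge 2j+2$. Lemma~\ref{lem:I}(i) gives $I(M)\ge jw/\sqrt{L+1}$, and applied to $j+1$ it gives $I(M+w)\ge(L-j)w/\sqrt{L+1}$. By concavity $I(M+w/2)\ge Lw/(2\sqrt{L+1})$, and hence
\[\rho wA\le\frac{\sqrt{L+1}}{L}\bigl(1-\nu(1-2\rho)\bigr).\]
In view of \eqref{eq:wallis}, the inequality \eqref{eq:goal} follows once we know
\[(2j+2)(L+1)\bigl(1-\nu(1-2\rho)\bigr)^2\le L^2.\]
If $L\ge 2j+3$, then the left side is at most $(L-1)(L+1)$. If $L=2j+2$, then $1-2\rho=2/L$ and $\nu\ge1/2$, so the left side is at most $L(L+1)(1-1/L)^2<L^2$.

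It remains to consider $L=2j+1$. Let $k=j+1\ge 2$, so that
\[w=\frac1{\ph(k)},\qquad M=\frac12-w,\qquad c_{j+1}=\frac1{2kw},\qquad\rho=\frac{k-1}{2k-1},\qquad\nu=\frac{4k-3}{3(2k-1)}.\]
By \eqref{eq:wallis} we have $w^{-2}>\pi(k+1/4)>3k+1$. Lemma~\ref{lem:I}(ii) now gives
\[\frac{A}{\sqrt{2\pi}}\le\frac{1-\nu}{1-4w^2}+\frac{\nu}{1-w^2}\le1+\frac{4(1-\nu)}{3(k-1)}+\frac{\nu}{3k}=1+\frac{12k^2-7k+3}{9k(k-1)(2k-1)}.\]
On the other hand, \eqref{eq:goal} says that $A/\sqrt{2\pi}$ is less than
\[\frac{2k-1}{2\pi k(k-1)w^2}>\frac{(2k-1)(4k+1)}{8k(k-1)}=1+\frac{6k-1}{8k(k-1)}.\]
So it is enough to have $8(12k^2-7k+3)\le9(6k-1)(2k-1)$. This is equivalent to $12k^2-16k-15\ge0$, which holds for all $k\ge2$.
\end{proof}

We can now carry out one step of the symmetrization. Note that the number $r$ of remaining coordinates does not grow.

\begin{prop}\label{prop:step}
Let $L\ge 2$ and $r\ge 1$. For every $f\in\cF(L-1,r)$ there exists $f'\in\cF(L,r)$ with $D(f')\le D(f)$. The inequality can be made strict unless $f$ is symmetric in its first $L$ coordinates or is an $(L-1)$-majority.
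\end{prop}
\begin{proof}
Write the points of the cube as $(u,y)$ with $u\in Q_L$ and $y\in Q_{r-1}$, and consider the section $f_y=f(\cdot,y)$. By Lemma~\ref{lem:height}, its restrictions to $u_L=0$ and $u_L=1$ are either $b_{L-1,j-1}$ and $b_{L-1,j}$ for some $j$, or are equal to each other. This leaves two possibilities:
\begin{itemize}
\item The section is a ball $b_{L,j}$. In this case we set $\theta(y)=j$.
\item The section is $b_{L-1,j}(u_1,\ldots,u_{L-1})$ for some $1\le j\le L-1$. Its support then consists of that of $b_{L,j}$ together with the points having $z(u)=j$ and $u_L=0$, which form a $j/L$ fraction of their layer. In this case we set $\theta(y)=j+1/2$.
\end{itemize}
Let $p_j=\Pr_y[\theta(y)=j+1/2]$.

The sections increase pointwise with $\theta$. Hence $\theta(y)$ never drops when a $0$ of $y$ is changed to a $1$ or a $1$ is moved to the left. We also have
\begin{equation}\label{eq:lip}
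\lceil\theta(y^{i\to1})\rceil\le\lfloor\theta(y^{i\to0})\rfloor+1.
\end{equation}
Indeed, suppose the left side equals $j+2$ with $j\ge0$. Then $f(u,y^{i\to1})=1$ whenever $z(u)=j+1$ and $u_L=0$. Moving the $1$ from $y_i$ to $u_L$ shows that $f(u,y^{i\to0})=1$ whenever $z(u)=j$ and $u_L=1$, so $\theta(y^{i\to0})\ge j+1$.

Let $\tau=(\tau_1,\ldots,\tau_{L-1})$ consist of independent random variables as in Definition~\ref{def:tau}. For $v\in\{0,1\}$, obtain $\theta_v$ from $\theta$ by replacing each value $j+1/2$ with $j+\tau_j$ if $\tau_j\in\{0,1\}$, and with $j+v$ if $\tau_j=1/2$. Define random Boolean functions on $Q_{L+r-1}$ and $Q_{L+r}$ by
\[f^v(u,y)=b_{L,\theta_v(y)}(u),\qquad F(u,y,v)=f^v(u,y).\]
Rounding preserves order, so by \eqref{eq:lip} each $\theta_v$ satisfies both conditions of Lemma~\ref{lem:height}. Thus $f^0$ and $f^1$ are shifted. Since $0\le\theta_1-\theta_0\le1$, the function $(y,v)\mapsto\theta_v(y)$ satisfies condition (b). By Lemmas~\ref{lem:height} and~\ref{lem:compress}, every outcome of $F$ can therefore be compressed to some $f'\in\cF(L,r)$ with $D(f')\le D(F)$. It remains to compare $D(F)$ with $D(f)$.

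\begin{claim}\label{cl:gain}
We have $\E_\tau\Per(F)\le\Per(f)-\sum_jp_j\delta_j$.
\end{claim}
\begin{proof}
Let $\bar f=\E_\tau(f^0+f^1)/2$. If $\theta(y)$ is an integer, then $\bar f_y=f_y$. If $\theta(y)=j+1/2$, then $\bar f_y=(1-\rho)b_{L,j}+\rho\,b_{L,j+1}$, where $\rho=j/L$. In both cases $\bar f_y$ and $f_y$ have the same sum over each layer of $Q_L$.

For $i>L$, the number $\rk_i(u,y)$ depends on $u$ only through $z(u)$. Hence the terms with $i>L$ in $\Lambda(f)$ and $\Lambda(\bar f)$ agree. The terms with $i\le L$ add up to $\E_y\Lambda(f_y)$ and $\E_y\Lambda(\bar f_y)$, respectively. All of the balls involved are shifted, so Lemma~\ref{lem:linear} gives
\[\Lambda(f)-\Lambda(\bar f)=\sum_jp_j\bigl[\Per(b_{L-1,j})-(1-\rho)\Per(b_{L,j})-\rho\,\Per(b_{L,j+1})\bigr].\]
Here and below $\rho=j/L$ and $w=w_{L,j}$ depend on $j$. We expand the bracket using \eqref{eq:ball}. Since $w_{L-1,j}=2(1-\rho)w$ and $\rho\,w_{L,j+1}=(1-\rho)wj/(j+1)$, the first terms of \eqref{eq:ball} contribute
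\[(1-\rho)w\left(\ph(j)-\frac{j}{j+1}\ph(j+1)\right)=(1-\rho)w\,c_{j+1}\]
by \eqref{eq:c}. Exchanging the roles of zeros and ones, the second terms contribute $\rho w\,c_{L-j+1}$. Applying Lemma~\ref{lem:linear} to $f$, $f^0$, and $f^1$, we obtain
\begin{equation}\label{eq:sym}
\E_\tau\frac{\Per(f^0)+\Per(f^1)}2=\Lambda(\bar f)=\Per(f)-\sum_jp_jw\bigl((1-\rho)c_{j+1}+\rho\,c_{L-j+1}\bigr).
\end{equation}

We now account for the new coordinate. We have $s_F(u,y,v)=s_{f^v}(u,y)$, except that the left side is larger by one if for some $j$ we have $z(u)=j$, $\theta(y)=j+1/2$, and $\tau_j=1/2$. At such a point the sections of $f^0$ and $f^1$ are $b_{L,j}$ and $b_{L,j+1}$, so
\begin{equation}\label{eq:codeg}
s_{f^0}(u,y)\ge j\qquad\text{and}\qquad s_{f^1}(u,y)\ge L-j.
\end{equation}
As the $c_k$ are decreasing, $\ph$ grows by at most $c_{j+1}$ when $v=0$ and by at most $c_{L-j+1}$ when $v=1$. Hence $\E_\tau\Per(F)$ exceeds \eqref{eq:sym} by at most
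\[\sum_jp_jw\min\{\rho,1-\rho\}\,(c_{j+1}+c_{L-j+1}).\]
Adding this to \eqref{eq:sym} leaves exactly $\Per(f)-\sum_jp_j\delta_j$.
\end{proof}

The next claim is an instance of a convexity principle of Lata{\l}a and Oleszkiewicz~\cite{LO}, whose short proof we include.

\begin{claim}\label{cl:loss}
We have $J(\E f)-\E_\tau J(\E F)\le\sum_jp_j\lambda_j$.
\end{claim}
\begin{proof}
We may assume that some $p_j$ is positive, as otherwise both sides vanish. Let $Z_y$ be the mean of $F(\cdot,y,\cdot)$, which is a function of $\tau$. It equals $M_{L,j}+\tau_jw_{L,j}$ if $\theta(y)=j+1/2$, and it is constant if $\theta(y)$ is an integer. In both cases $m_y:=\E_\tau Z_y$ is the mean of $f_y$. Let $Z=\E_yZ_y=\E F$ and $m=\E_ym_y=\E f$, and note that these lie in $(0,1)$. Taylor's formula gives
\[J(m)-\E_\tau J(Z)=2\sqrt{2\pi}\int_0^1(1-t)\,\E_\tau\frac{(Z-m)^2}{I(m+t(Z-m))}\,dt.\]
By the concavity of $I$ and the Cauchy--Schwarz inequality,
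\[\frac{(Z-m)^2}{I(m+t(Z-m))}\le\frac{\bigl(\E_y(Z_y-m_y)\bigr)^2}{\E_yI(m_y+t(Z_y-m_y))}\le\E_y\frac{(Z_y-m_y)^2}{I(m_y+t(Z_y-m_y))},\]
where terms with $Z_y=m_y$ are read as $0$. Using Taylor's formula again, we conclude that $J(m)-\E_\tau J(Z)\le\E_y[J(m_y)-\E_\tau J(Z_y)]=\sum_jp_j\lambda_j$.
\end{proof}

The two claims and Lemma~\ref{lem:twoPoint} give
\[\E_\tau D(F)\le D(f)-\sum_jp_j(\delta_j-\lambda_j)\le D(f),\]
so some outcome of $\tau$ yields the desired function $f'$.

For the last statement, the second inequality above is strict if $p_j>0$ for some $j\ne L/2$. We may thus assume that $p_j=0$ for all $j\ne L/2$. If every $p_j$ vanishes, then $f$ is symmetric in $u$. Otherwise $L$ is even and $p_j>0$ for $j=L/2$. If $p_j=1$, then $f=b_{L-1,L/2}$ is an $(L-1)$-majority.

Finally, if $0<p_j<1$, then some $y$ with $\theta(y)=j+1/2$ has a neighbor $y'$ for which $\theta(y')$ is an integer. Take any $u$ with $z(u)=j$. If $\theta(y')\ge j+1$, then $f^0(u,y')\ne f^0(u,y)$, and if $\theta(y')\le j$, then $f^1(u,y')\ne f^1(u,y)$. So one of the bounds in \eqref{eq:codeg} is strict at $(u,y)$. As the $c_k$ are strictly decreasing, Claim~\ref{cl:gain} is then strict.
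\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f$ be a Boolean function on $Q_n$. By Lemma~\ref{lem:compress}, we can compress $f$ to a shifted function $f^*$ with $D(f^*)\le D(f)$. After adding a last coordinate on which it does not depend, we have $f^*\in\cF(1,n)$. Repeated use of Proposition~\ref{prop:step} gives, for every $L$, a member of $\cF(L,n)$ on which $D$ is at most $D(f)$. Lemma~\ref{lem:limit} then implies $D(f)\ge0$.

Constants have $D(f)=0$, as do majorities by \eqref{eq:maj}. Conversely, suppose that $f$ is not constant and $D(f)=0$. Since $D\ge 0$ always, equality holds in every compression leading to $f^*$, and $D(f^*)=0$. The function $f^*$ is not symmetric in all $n+1$ coordinates, because it is nonconstant and ignores the last one. Let $L$ be least such that $f^*$ is not symmetric in its first $L$ coordinates, so that $f^*\in\cF(L-1,n+2-L)$. The inequality of Proposition~\ref{prop:step} cannot be strict, so $f^*$ is a majority. By Lemma~\ref{lem:compress}, so is $f$.
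\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:g} and~\ref{cor:Margulis}]
Let $\eta=\inf_{k\ge1}g(k)/\ph(k)$. For balanced $f$ we have $\E g(s_f)\ge\eta\,\E\ph(s_f)\ge2\eta$, and $2\eta=\inf_\ell\E g(s_{\Maj_\ell})$ by \eqref{eq:maj}. This proves Corollary~\ref{cor:g}.

For $s\ge1$, strict concavity and \eqref{eq:c} give
\[\ph(s)\le\ph(k)+c_{k+1}(s-k)=\frac{\ph(k)}{2k+1}(s+k+1),\]
with equality exactly when $s\in\{k,k+1\}$. Together with Theorem~\ref{thm:main}, this gives the inequality of Corollary~\ref{cor:Margulis} and its equality cases. Its last statement follows by taking $k=(\ell+1)/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:moments}]
For $k\ge 1$ let $X_k=k/\ph(k)$ and $Y_k=k^\beta/\ph(k)$, so that a $(2k-1)$-majority has $\E s_f=2X_k$ and $\E s_f^\beta=2Y_k$. We have $X_{k+1}-X_k=1/(2\ph(k))>0$ and
\[\kappa_k:=\frac{Y_{k+1}-Y_k}{X_{k+1}-X_k}=(2k+1)(k+1)^{\beta-1}-2k^\beta=k^{\beta-1}h(1/k),\]
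where $h(t)=((2+t)(1+t)^{\beta-1}-2)/t$ is analytic at $0$ with $h(0)=2\beta-1<0$. Thus there is some $k_0$ such that $\kappa_k$ is negative and increasing for $k\ge k_0$.

Let $m=(\ell+1)/2$, which we may assume is at least $k_0$, and consider the line through $(X_m,Y_m)$ of slope $\kappa_m$. It lies weakly below every point $(X_k,Y_k)$ with $k\ge k_0$. Its intercept $\alpha=Y_m-\kappa_mX_m$ is positive and $O(m^{\beta-1/2})$, so for large $m$ it also lies below the finitely many points with $k<k_0$. With $\gamma=-\kappa_m>0$, this says
\[k^\beta\ge\alpha\ph(k)-\gamma k\qquad\text{for all }k\ge0.\]

Let $f$ be balanced, and compress it to a shifted function $f^*$. Since $f^*$ is monotone and $n\in\{2m-1,2m\}$, we have
\[\E s_{f^*}=\E\Bigl[(2f^*(x)-1)\sum_{i=1}^n(2x_i-1)\Bigr]\le\E\Bigl|\sum_{i=1}^n(2x_i-1)\Bigr|=2X_m.\]
Lemma~\ref{lem:compress} and Theorem~\ref{thm:main} now give
\[\E s_f^\beta\ge\E s_{f^*}^\beta\ge\alpha\,\E\ph(s_{f^*})-\gamma\,\E s_{f^*}\ge2\alpha-2\gamma X_m=2Y_m,\]
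and $\ell$-majorities attain this bound. If equality holds, then $f^*$ is a majority with $\E s_{f^*}=2X_m$, and hence an $\ell$-majority. By Lemma~\ref{lem:compress}, so is $f$.

For the last statement, fix $n$. The noise changes the value of $f$ at $x$ with probability $\varepsilon s_f(x)+O(\varepsilon^2)$, so
\[S_{\beta,\varepsilon}(f)=1+\varepsilon^\beta\,\E s_f^\beta+O(\varepsilon^{2\beta}).\]
There are finitely many $f$, so for small $\varepsilon$ every minimizer of $S_{\beta,\varepsilon}$ also minimizes $\E s_f^\beta$. All $\ell$-majorities have the same value of $S_{\beta,\varepsilon}$, and the result follows.
\end{proof}

Our proof uses both sides of the boundary in an essential way. If only one side is counted, then the gain $\delta_j$ vanishes for half of the values of $j$. In fact the one-sided bound $\E[f\cdot\ph(s_f)]\ge J(\E f)/2$ is false in general, as $f=x_1x_2$ shows. It does follow from Theorem~\ref{thm:main} when negating every coordinate negates $f$, and we do not know whether it holds for all balanced $f$.

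We have not tried to find the least $n$ for which Corollary~\ref{cor:moments} holds. Some restriction is needed, since for fixed $n\ge 3$ a dictator beats every larger majority when $\beta$ is close to $1/2$. Our argument also says nothing about $S_{q,\varepsilon}$ away from the low-noise limit. Finally, Ky and Dang~\cite{KD} have conjectured an inequality for first-level Fourier coefficients whose equality cases are again the odd majorities, and it would be interesting to know whether a similar symmetrization applies to it.

\end{document}
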